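\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Euler in $L^2$: a dichotomy, and prevalent ill-posedness]{The Euler equations in $L^2$: a dichotomy for all initial data\\ and ill-posedness for prevalent ones}
\author{Claude}
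\date{Autonomous unpublished manuscript}

\begin{abstract}
Galeati proved that the 2D Euler equations are well-posed for a residual set of initial data in $L^2$, and asked about measure-theoretic notions of genericity. We identify the largest set of data for which his conclusions hold on $\T^d$, $d\geq2$, and show that its complement is prevalent.
Every datum has a time $T_*\in[0,+\infty]$ such that the problem is well-posed before $T_*$ and has a continuum of energy-conserving solutions after $T_*$.
Our main estimate is a converse to weak-strong uniqueness: if $T_*>0$, then along a sequence of scales the datum is approximated at a definite rate by fields of bounded vorticity. In 2D this rate is faster than any power.
Hence $T_*=0$ for prevalent data in every dimension, for vortex sheets in 2D and 3D, for 2D data with a power-like singularity of the vorticity, and for 3D data with Kolmogorov spectrum.

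\medskip
\noindent\textbf{MSC Classification (2020):} 35Q31, 35A02, 35D30.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the incompressible Euler equations on $\T^d=\R^d/\mathbb{Z}^d$, $d\geq 2$:
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\\
\nabla\cdot u=0,\quad u|_{t=0}=u_0.
\end{cases}
\end{equation}
The datum belongs to the space $L^2_\sigma$ of square integrable, divergence free fields with zero mean, whose norm we denote by $\|\cdot\|$. Weak solutions are always taken weakly continuous in time with values in $L^2_\sigma$. They are called \emph{admissible} if $\|u_t\|\leq\|u_0\|$ for all $t$, where $u_t=u(t,\cdot)$.

For $d=2$, Galeati \cite[Thm.~1.1]{Gal26} constructed a residual set $\cG\subset L^2_\sigma$ of data having a global, energy-conserving solution. This solution is unique among admissible measure-valued solutions, and it is the strong limit of Navier--Stokes solutions. His theorem gives no information outside $\cG$. He observes that $\cG$ is built like a residual null set of real numbers, and proposes to investigate well-posedness in the sense of prevalence \cite[Rem.~1.5]{Gal26}.

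We answer this question. The first step is a version of his theorem which covers every datum and every dimension.

\begin{theorem}\label{thm:dichotomy}
Let $d\geq2$. To every $u_0\in L^2_\sigma$ one can associate $T_*=T_*(u_0)\in[0,+\infty]$ so that:
\begin{itemize}
\item[a)] There is a global weak solution $u$ to \eqref{eq:euler} with $\|u_t\|=\|u_0\|$ for every $t\neq T_*$. If $T_*\in\{0,+\infty\}$, this holds for every $t$ and $u\in C([0,+\infty);L^2_\sigma)$.
\item[b)] For $\tau<T_*$, $u$ is the only admissible measure-valued solution on $[0,\tau]$. If $u^n$ are Leray--Hopf solutions of the Navier--Stokes equations with viscosities $\nu_n\to0^+$ and data $u^n_0\to u_0$ in $L^2_\sigma$, then
\[
\lim_{n\to\infty}\sup_{t\in[0,\tau]}\|u^n_t-u_t\|=0,\qquad \lim_{n\to\infty}\nu_n\int_0^\tau\|\nabla u^n_t\|^2\dd t=0.
\]
\item[c)] If $T_*<+\infty$, there is a continuum of solutions as in a) which are pairwise different at every time $t>T_*$. There is also an admissible weak solution with $\|u_t\|<\|u_0\|$ for every $t>T_*$.
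\item[d)] The set $\cG_*:=\{T_*=+\infty\}$ is a $G_\delta$ subset of $L^2_\sigma$. It is dense if $d=2$.
\end{itemize}
\end{theorem}

Thus $\cG_*$ is the largest set on which the conclusions of \cite[Thm.~1.1]{Gal26} hold, and uniqueness alone implies all the others. Theorem~\ref{thm:dichotomy} refines a recent result of Demmel and Wiedemann \cite{DW26}; see Section~\ref{subsec:literature}.

The main result of the paper relates $T_*$ to a quantity which can be read off the datum. Let $\Omega(w):=\nabla w-(\nabla w)^T$ be the vorticity of $w$, and set
\[
Y_K:=\{w\in L^2_\sigma:\|\Omega(w)\|_{L^\infty}\leq K\},\qquad \dist_K(u_0):=\min_{w\in Y_K}\|u_0-w\|.
\]
We use the convention $1/(d-2)=+\infty$ for $d=2$.

\begin{theorem}\label{thm:liouville}
Let $u_0\in L^2_\sigma$.
\begin{itemize}
\item[i)] If $d\geq2$ and $T_*(u_0)>0$, then
\[
\liminf_{K\to\infty}K^\gamma\dist_K(u_0)=0\qquad\text{for every }\gamma<\frac1{d-2}.
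\]
\item[ii)] If $d=2$ and $T_*(u_0)>0$, then
$\dist_K(u_0)\leq\exp\big(-\exp(\tfrac15\sqrt{\log K})\big)$ for an unbounded set of $K$.
\item[iii)] Conversely, let $d=2$, and suppose that for every $A>0$ one has $\dist_K(u_0)\leq\exp(-\exp(AK))$ for an unbounded set of $K$. Then $T_*(u_0)=+\infty$.
\end{itemize}
\end{theorem}

In two dimensions, the only data with a unique solution, even for a short time, are therefore analogues of Liouville numbers. The role of the rationals is played by fields of bounded vorticity. Such data are negligible in a strong sense. Following \cite{HSY92}, a Borel subset $P$ of a Banach space $X$ is \emph{prevalent} if there is a compactly supported probability measure $\mu$ on $X$ with $\mu(P-g)=1$ for all $g\in X$.

\begin{theorem}\label{thm:prevalence}
Let $d\geq2$. There is $f\in L^2_\sigma$ such that, for every $g\in L^2_\sigma$, the set
\[
\{a\in\R: T_*(g+af)>0\}
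\]
has Hausdorff dimension zero. In particular $\{T_*=0\}$ is prevalent in $L^2_\sigma$. If $d=2$, the same is true in $L^2_\sigma\cap X$ for each of the spaces $X=W^{1,p}$ with $p<\infty$, $X=C^\alpha$ with $\alpha<1$, and $X=H^s$ with $s<2$.
\end{theorem}

So in 2D, Baire-generic data are globally well-posed, while prevalent data have a continuum of solutions in $C([0,+\infty);L^2_\sigma)$, all conserving energy and all separating at time zero. The ranges of $p,\alpha,s$ cannot be enlarged, except possibly to $s=2$, since data of bounded vorticity belong to $\cG_*$.

Theorem~\ref{thm:liouville} also applies to individual data, with no symmetry or stationarity assumption. Below, $\Pi_{>N}$ is the projection on frequencies of modulus larger than $N$, and $J_\ell$ is a standard mollifier at scale $\ell$.

\begin{corollary}\label{cor:examples}
One has $T_*(u_0)=0$ in each of the following cases:
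\begin{itemize}
\item[i)] $d\geq2$, and $\|\Pi_{>N}u_0\|\geq cN^{-h}$ for all large $N$, with $c>0$ and $0<h<1/(d-1)$.
\item[ii)] $d\in\{2,3\}$, and in some ball $u_0$ is uniformly continuous on both sides of a $C^1$ hypersurface, across which it has a non-zero jump.
\item[iii)] $d=2$, and $\|J_\ell\,\Omega(u_0)\|_{L^\infty}\geq\ell^{-a}$ for all small $\ell$, with $a>0$.
\end{itemize}
\end{corollary}

For $d=3$, case i) includes the Kolmogorov exponent $h=1/3$. Case iii) holds whenever the scalar vorticity is at least $c|x-x_0|^{-a}$ near a point $x_0$, for some $c,a>0$.

The mechanism behind Theorem~\ref{thm:liouville} is the following. Allow a subsolution an excess energy $\eps$, and minimize its kinetic energy at time $t$. The energy saved so far can be spent on a Reynolds stress, placed where the strain is largest, and this saves more energy. We show that the strain of the minimizer is therefore bounded by the logarithmic derivative of the saving (Proposition~\ref{prop:strain}). If the solution is unique, the saving vanishes as $\eps\to0$, so the solution is very close to fields of controlled strain. We then carry this information back to time zero. Vortex stretching is responsible for the exponent $1/(d-2)$.

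\begin{remark}\label{rem:limits}
Several questions remain open here. We treat only the torus, whereas \cite{Gal26} also covers $\R^2$. For $d\geq3$ we do not know whether $\cG_*$ is dense, nor whether $1/(d-2)$ is optimal. For $d=2$ there is a gap between ii) and iii) in Theorem~\ref{thm:liouville}; by Remark~\ref{rem:shear}, the rate in ii) can be improved at most to an exponential one. We do not exclude a drop of energy at the single time $T_*$; if it occurs, it occurs for every admissible solution. Finally, for $t>T_*$ we claim nothing about the local energy inequality or about selection by vanishing viscosity.
\end{remark}

\subsection{Relations with the existing literature}\label{subsec:literature}

\textit{Existence.} Weak solutions for all $L^2$ data were constructed in \cite{Wie11}, and admissible ones for a dense set of data in \cite{SW12}. Demmel and Wiedemann \cite{DW26} recently obtained admissible weak solutions for every datum, with energy equality for almost every time. They also state, without proof, that non-uniqueness is equivalent to the existence of a subsolution which loses energy. Our proof of Theorem~\ref{thm:dichotomy} uses the same strategy as theirs: restart a subsolution once it has lost energy, take a convex combination, and mollify. We do this at a sequence of times decreasing to $T_*$, which reduces the exceptional times to at most one. As a by-product we obtain the strong energy inequality, left open in \cite[Sec.~1.4]{DW26}; see Corollary~\ref{cor:strong}.

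\textit{Wild initial data.} Non-uniqueness of admissible solutions goes back to De Lellis and Sz\'ekelyhidi \cite{DLS10}, and it holds for a dense set of data \cite{SW12}. Explicit examples include the flat vortex sheet \cite{Sze11}, sufficiently regular planar vortex sheets \cite{MS23}, and truncated power-law vortices \cite{Men24}. These works produce bounded solutions, which ours need not be.

The result closest to Corollary~\ref{cor:examples} is due to Cheskidov, Zeng and Zhang \cite{CZZ26}, who treat classes of data in $C^{\alpha}$ and $W^{1,p}$. Besides roughness and intermittency conditions, their main theorems assume that the datum and all its images under radial Fourier multipliers are steady solutions. For such data and $d\geq3$, they reach higher regularity than we do. Theorem~\ref{thm:liouville} has no structural assumption, and this is what allows us to reach a prevalent set.

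\textit{Uniqueness and energy minimization.} Weak-strong uniqueness for measure-valued solutions is due to \cite{BDLS11}; see \cite{DRIS23} for weak-strong uniqueness under exponential integrability of the strain. Point iii) of Theorem~\ref{thm:liouville} combines Yudovich's argument \cite{Yud63} with the idea of \cite{Gal26}. Minimizing energy over a convex set of generalized solutions was proposed as a selection principle by Lasarzik \cite{Las20}. The threshold in Point i) is related to Chae's observation \cite{Cha10} that a Type I bound with a small constant prevents blow-up. We are not aware of earlier versions of Proposition~\ref{prop:strain}, of Points i)--ii) of Theorem~\ref{thm:liouville}, or of Theorem~\ref{thm:prevalence}.

\subsection{Notations and conventions}
\begin{itemize}
\item $\langle\cdot,\cdot\rangle$ is the $L^2$ product, $\|\cdot\|_\infty$ the $L^\infty$ norm, and $\mathbb P$ the orthogonal projection onto $L^2_\sigma$. Convergence in $C_w([0,\tau];L^2_\sigma)$ is weak convergence, uniformly in time.
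\item $(\nabla w)_{ij}=\partial_jw_i$, and $S(w):=\frac12(\nabla w+(\nabla w)^T)$ is the strain. Matrices carry the Frobenius norm. Symmetric matrices are ordered as quadratic forms.
\item For a matrix-valued measure $M$ on $\T^d$ we write $[M]:=\tr M(\T^d)$.
\item $J_\ell$, $\ell\in(0,1)$, is convolution with a fixed non-negative, smooth, compactly supported kernel of mass one, rescaled by $\ell$.
\item $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on $d$ and on quantities fixed in the argument at hand.
\end{itemize}

\subsection{Structure of the paper}
Section~\ref{sec:sub} introduces the energy deficit and proves the key estimate on its growth. Section~\ref{sec:known} recalls the classical results that we need. The main results are proved in Section~\ref{sec:proofs}, and some consequences are given in Section~\ref{sec:further}. Appendix~\ref{app} contains two routine proofs.

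\section{Subsolutions and the energy deficit}\label{sec:sub}

\begin{definition}
A \emph{subsolution with bound $E$} is a pair $(u,M)$, where $u\in C_w([0,+\infty);L^2_\sigma)$ and $(M_t)_t$ is a weakly-$*$ measurable family of measures with values in symmetric matrices, such that
\begin{gather}
\langle u_t-u_s,\varphi\rangle=\int_s^t\!\!\int_{\T^d}\nabla\varphi:\mathrm{d}M_r\dd r\qquad\text{for all $s<t$ and all smooth }\varphi\in L^2_\sigma,\label{eq:sub1}\\
M_t\geq u_t\otimes u_t\dd x,\qquad[M_t]\leq E\qquad\text{for a.e. }t.\label{eq:sub2}
\end{gather}
\end{definition}

By weak continuity, $\|u_t\|^2\leq E$ for every $t$. Subsolutions can be concatenated at a time when their velocities agree. By Jensen's inequality, countable convex combinations of subsolutions with bound $E$ are subsolutions with bound $E$.

An \emph{admissible measure-valued solution} \cite{BDLS11,Gal26} is a generalized Young measure $(\mu,\lambda,\mu^\infty)$ whose moments
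\[
u_t(x)=\int z\dd\mu_{t,x},\qquad M_t=\Big(\int z\otimes z\dd\mu_{t,x}\Big)\dd x+\Big(\int z\otimes z\dd\mu^\infty_{t,x}\Big)\lambda_t
\]
satisfy \eqref{eq:sub1}--\eqref{eq:sub2} with $E=\|u_0\|^2$ on the time interval considered. If $M=u\otimes u$, then taking traces gives $\mu_{t,x}=\delta_{u_t(x)}$ and $\lambda=0$, and $u$ is a weak solution.

The following compactness lemma is standard; it is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:compact}
Let $u^n\in C_w([0,+\infty);L^2_\sigma)$ and $M^n\geq u^n\otimes u^n$, with $[M^n_t]$ bounded on bounded time intervals, uniformly in $n$. Suppose that for each trigonometric polynomial $\varphi\in L^2_\sigma$, \eqref{eq:sub1} holds up to an error which tends to zero locally uniformly in $s,t$. Then, along a subsequence, $u^n\to u$ in $C_w([0,\tau];L^2_\sigma)$ for every $\tau$, and $M^n\to M$ weakly-$*$. The limit satisfies \eqref{eq:sub1} and $M\geq u\otimes u$.
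\end{lemma}

We shall need to restart a subsolution while applying a prescribed stress.

\begin{lemma}\label{lem:restart}
Let $y\in L^2_\sigma$ and let $\Sigma=\Sigma(x)\geq0$ be a smooth symmetric matrix field. There is a pair $(u,M)$ satisfying \eqref{eq:sub1}, $u_0=y$ and $M\geq u\otimes u$, such that
\[
\|u_t\|^2\leq e(t)\ \text{ for all }t,\qquad[M_t]\leq e(t)+[\Sigma]\ \text{ for a.e. }t,\qquad e(t):=\|y\|^2-2\int_0^t\langle u_r,\dv\Sigma\rangle\dd r.
\]
In particular, taking $\Sigma=0$, every $y$ is the initial value of a subsolution with bound $\|y\|^2$.
\end{lemma}

\begin{proof}
Solve the Galerkin system $\partial_tu^n+\Pi_{\leq n}\mathbb P\dv(u^n\otimes u^n+\Sigma)=0$ with $u^n_0=\Pi_{\leq n}y$. Its solution satisfies
\[
\|u^n_t\|^2=\|u^n_0\|^2-2\int_0^t\langle u^n_r,\dv\Sigma\rangle\dd r,
\]
so it is global and locally bounded, uniformly in $n$. Apply Lemma~\ref{lem:compact} with $M^n=u^n\otimes u^n+\Sigma$. Along the subsequence, $\|u^n_t\|^2\to e(t)$ locally uniformly, and both bounds follow.
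\end{proof}

Fix $u_0\in L^2_\sigma$ and $\eps\geq0$, and put $E_\eps:=\|u_0\|^2+\eps$. Let $\cA^\eps_t$ be the set of values at time $t$ of the subsolutions with bound $E_\eps$ which start from $u_0$. By the two lemmas, $\cA^\eps_t$ is non-empty, convex and weakly compact. Let $v^\eps_t$ be its unique element of minimal norm. We define the \emph{energy deficit} and the time $T_*$ by
\begin{equation}\label{eq:deficit}
D_\eps(t):=E_\eps-\|v^\eps_t\|^2,\qquad T_*(u_0):=\sup\{t\geq0:D_0(t)=0\}.
\end{equation}

\begin{lemma}\label{lem:deficit}
The following hold:
\begin{itemize}
\item[i)] $\|y-v^\eps_t\|^2\leq D_\eps(t)$ for every $y\in\cA^\eps_t$.
\item[ii)] $D_\eps$ is non-decreasing, and $D_\eps(0)=\eps$.
\item[iii)] For fixed $t$, the map $(u_0,\eps)\mapsto D_\eps(t)$ is upper semicontinuous.
\item[iv)] The map $t\mapsto v^\eps_t\in L^2_\sigma$ is continuous outside a countable set, hence measurable.
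\end{itemize}
\end{lemma}

\begin{proof}
Minimality gives $\langle y-v^\eps_t,v^\eps_t\rangle\geq0$. Hence $\|y-v^\eps_t\|^2\leq\|y\|^2-\|v^\eps_t\|^2$, which yields i). For ii), follow a subsolution which reaches $v^\eps_t$ and restart it there by Lemma~\ref{lem:restart} with $\Sigma=0$. For iii), apply Lemma~\ref{lem:compact} to subsolutions reaching the minimizers, and use weak lower semicontinuity of the norm.

For iv), let $D_\eps$ be continuous at $t$ and let $t_n\to t$. By Lemma~\ref{lem:compact}, every weak limit point of $v^\eps_{t_n}$ belongs to $\cA^\eps_t$. Its norm is at most $\lim_n\|v^\eps_{t_n}\|=\|v^\eps_t\|$, so it equals $v^\eps_t$. Since the norms converge, the convergence is strong.
\end{proof}

The next statement is the key estimate of the paper. Weak-strong stability bounds the growth of the deficit by the strain of a regular solution. Here the inequality goes the other way, and no regularity is assumed.

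\begin{proposition}[The deficit controls the strain]\label{prop:strain}
Let $\eps>0$ and set $k(t):=D_\eps'(t)/(2D_\eps(t))$. At every $t$ where $D_\eps$ is differentiable, $S(v^\eps_t)\in L^\infty$ and
\begin{equation}\label{eq:strain}
-k(t)\,\Id\leq S(v^\eps_t)\leq(d-1)k(t)\,\Id.
\end{equation}
Moreover, for $s<t$,
\begin{equation}\label{eq:intk}
\int_s^tk(r)\dd r\leq\frac12\log\frac{D_\eps(t)}{D_\eps(s)}.
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:intk} holds because $\log D_\eps$ is monotone. To prove \eqref{eq:strain}, write $v=v^\eps_t$ and take a smooth $\Sigma\geq0$ with $[\Sigma]<D_\eps(t)$. Let $(u,M)$ and $e$ be given by Lemma~\ref{lem:restart} with $y=v$. Since $e$ is continuous and $e(0)=E_\eps-D_\eps(t)$, we have $e+[\Sigma]\leq E_\eps$ on $[0,h]$ for small $h$.

Now follow a subsolution which reaches $v$ at time $t$, then follow $(u,M)$ for a time $h$, and then restart with zero stress. The result is a subsolution with bound $E_\eps$. Hence $u_h\in\cA^\eps_{t+h}$ and
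\[
D_\eps(t+h)\geq E_\eps-e(h)=D_\eps(t)+2\int_0^h\langle u_r,\dv\Sigma\rangle\dd r.
\]
Divide by $h$ and let $h\to0$. By weak continuity of $u$, we get $D_\eps'(t)\geq2\langle v,\dv\Sigma\rangle$.

Choose $\Sigma=c\,\phi\,\xi\otimes\xi$, where $|\xi|=1$, $\phi\geq0$ is smooth with $\int\phi=1$, and $c\uparrow D_\eps(t)$. We obtain $\langle\xi\cdot S(v)\xi,\phi\rangle\geq-k(t)$. Thus $S(v)+k(t)\Id$ is a non-negative matrix-valued distribution, and so it is a measure. Since $\dv v=0$, its trace is the constant $d\,k(t)$. It therefore lies between $0$ and $d\,k(t)\Id$.
\end{proof}

\section{Known results for classical and weak solutions}\label{sec:known}

\subsection{Classical solutions and their estimates}

For $f\in L^2_\sigma$ one has $\Delta f=2\dv S(f)=\dv\Omega(f)$. Let $B$ denote either $S(f)$ or $\Omega(f)$. Then $\nabla f$ is obtained from $B$ by a Calder\'on--Zygmund operator, and so
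\begin{gather}
\|\nabla f\|_{L^p}\lesssim_p\|B\|_\infty\quad(p<\infty),\qquad\|f-J_\ell f\|\lesssim\ell\|B\|_\infty,\label{eq:korn}\\
\|\nabla f\|_\infty\lesssim a\log(e+b/a)\qquad\text{if }\|B\|_\infty\leq a,\ \|\nabla B\|_\infty\leq b.\label{eq:log}
\end{gather}
The last inequality follows by summing the bound $C\min(a,2^{-j}b)$ on the Littlewood--Paley blocks of $\nabla f$. We also use that the second derivatives of $f$ are linear combinations of first derivatives of $S(f)$.

A smooth datum has a unique smooth solution $W$, forward and backward in time. It can be continued as long as $\Gamma(t):=|\int_0^t\|\nabla W_r\|_\infty\dd r|$ stays finite, and
\begin{equation}\label{eq:classical}
\|W_t\|_{H^m}\leq e^{C_m\Gamma(t)}\|W_0\|_{H^m},\qquad\|\Omega(W_t)\|_\infty\leq e^{2\Gamma(t)}\|\Omega(W_0)\|_\infty.
\end{equation}
For $d=2$ the solution is global and $\|\Omega(W_t)\|_\infty$ is constant; see \cite{MB02}. We use the following consequences, proved in Appendix~\ref{app}.

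\begin{lemma}\label{lem:short}
There is $c_0=c_0(d)>0$ with the following property. Let $w\in Y_K$, $\ell\in(0,1)$, and let $W$ be the smooth solution with $W_0=J_\ell w$.
\begin{itemize}
\item[i)] If $|t|K\log(e/\ell)\leq c_0$, then $W$ exists up to time $t$, $\Gamma(t)\leq1$ and $W_t\in Y_{e^2K}$.
\item[ii)] If $d=2$ and $|t|K\leq c_0$, then $\Gamma(t)\leq\frac14\log(e/\ell)$ and $W_t\in Y_K$.
\end{itemize}
\end{lemma}

\subsection{Weak-strong stability and convex integration}

Given a subsolution $(u,M)$ with bound $E$, and $w\in L^2_\sigma$, set
\[
\rho_t(w):=\big(E-\|u_t\|^2+\|u_t-w\|^2\big)^{1/2}.
\]
This is a $1$-Lipschitz function of $w$. If $W$ is a smooth Euler solution on $[s,t]$, then \cite{BDLS11}
\begin{equation}\label{eq:ws}
\rho_t(W_t)\leq\rho_s(W_s)\exp\Big(\int_s^t\|\nabla W_r\|_\infty\dd r\Big).
\end{equation}
Indeed, by \eqref{eq:sub1}, the derivative of $\rho_t(W_t)^2=E-2\langle u_t,W_t\rangle+\|W_t\|^2$ equals $-2\int\nabla W_t:\mathrm dR_t$. Here $R=M-u\otimes u+(u-W)\otimes(u-W)$ is non-negative, and $[R_t]\leq\rho_t(W_t)^2$.

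We use convex integration only through the subsolution criterion of De Lellis and Sz\'ekelyhidi \cite[Sec.~3]{DLS10}, in the periodic form given in \cite{Wie11}.

\begin{proposition}\label{prop:ci}
Let $g\in C((0,+\infty)\times\T^d)\cap C([0,+\infty);L^1)$ with $\sup_t\int g_t<\infty$. Let $\bar u\in C_w([0,+\infty);L^2_\sigma)$. Suppose that $\bar u$, a symmetric traceless field $U$ and a function $q$ are smooth on $(0,+\infty)\times\T^d$ and satisfy there
\[
\partial_t\bar u+\dv U+\nabla q=0,\qquad\bar u\otimes\bar u-U<\frac gd\,\Id.
\]
Then \eqref{eq:euler} has a global weak solution $u$ with datum $\bar u_0$ such that, for every $t>0$, $|u_t|^2=g_t$ a.e.\ in $\T^d$.
\end{proposition}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:dichotomy}}

Let $T_*$ be defined by \eqref{eq:deficit}, and set $E=\|u_0\|^2$. In this proof, subsolutions have bound $E$.

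\textit{Step 1: Before $T_*$.} For $t<T_*$ we have $D_0(t)=0$. By Lemma~\ref{lem:deficit}, $\cA^0_t$ consists of a single point $u_t$, and $\|u_t\|^2=E$. Then \eqref{eq:sub2} forces $M=u\otimes u$. So all subsolutions starting from $u_0$ coincide on $[0,T_*)$ with one weak solution $u$. Its norm is constant, so it is strongly continuous. A measure-valued solution on $[0,\tau]$ extends to a global subsolution by Lemma~\ref{lem:restart}, and the uniqueness in b) follows.

Let $u^n$ be as in b). Lemma~\ref{lem:compact} applies with $M^n=u^n\otimes u^n$, and every limit point is a subsolution. Hence $u^n\to u$ in $C_w([0,\tau];L^2_\sigma)$. Since $\{u_t:t\leq\tau\}$ is compact in $L^2$,
\[
\|u^n_t-u_t\|^2\leq\|u^n_0\|^2-2\langle u^n_t,u_t\rangle+E\longrightarrow0
\]
uniformly on $[0,\tau]$. The energy inequality then gives $2\nu_n\int_0^\tau\|\nabla u^n_t\|^2\dd t\leq\|u^n_0\|^2-\|u^n_\tau\|^2\to0$. This proves b), and also a) when $T_*=+\infty$.

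\textit{Step 2: A subsolution with spare energy.} Let $T_*<+\infty$. By weak continuity, all subsolutions starting from $u_0$ have the same value $y$ at time $T_*$. Translate time so that $T_*$ becomes $0$. We claim that there are a subsolution $(u,M)$ starting from $y$ and a non-decreasing function $\zeta>0$ on $(0,+\infty)$ such that
\begin{equation}\label{eq:spare}
[M_t]\leq\min\{\|y\|^2,\,E-\zeta(t)\}\qquad\text{for a.e. }t>0.
\end{equation}
If $\|y\|^2<E$, this follows from Lemma~\ref{lem:restart}. If $\|y\|^2=E$, take $t_n\downarrow0$, so that $D_0(t_n)>0$. Let $(u^n,M^n)$ be a subsolution which reaches $v^0_{t_n}$ at time $t_n$ and is restarted there. Then $[M^n_t]\leq E-D_0(t_n)$ for $t>t_n$. The combination $\sum_{n\geq1}2^{-n}(u^n,M^n)$ satisfies \eqref{eq:spare} with $\zeta(t)=\sum_{t_n<t}2^{-n}D_0(t_n)$.

\textit{Step 3: Smoothing.} Let $(\chi_j)_{j\geq1}$ be a smooth, locally finite partition of unity on $(0,+\infty)$ with compact supports. Let $\eta>0$ be a continuous function on $(0,+\infty)$, to be chosen. Let $(u^j,M^j)$ be a space-time mollification of $(u,M)$, with non-negative kernel, at a scale smaller than $\frac12\inf\operatorname{supp}\chi_j$. Since $u$ is continuous with values in $H^{-1}$, we can take this scale so small that
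\[
(\chi_j+|\chi_j'|)(t)\,\|u^j_t-u_t\|_{H^{-1}}\leq2^{-j}\eta(t)\qquad\text{for all }t>0.
\]
Define
\[
\bar u=\sum_j\chi_ju^j,\qquad N=\sum_j\chi_jM^j,\qquad F=\sum_j\chi_j'u^j=\sum_j\chi_j'(u^j-u),\qquad Q=2S(\Delta^{-1}F).
\]
These fields are smooth for $t>0$. The field $Q$ is symmetric and traceless, with $\dv Q=F$ and $\|Q_t\|\leq C_1\eta(t)$. Therefore $U:=N-\frac{\tr N}d\Id-Q$ satisfies $\partial_t\bar u+\dv U+\nabla q=0$ for a smooth $q$. By Jensen's inequality $N\geq\bar u\otimes\bar u$, so
\[
\bar u\otimes\bar u-U\leq\frac gd\,\Id,\qquad g:=\tr N+d|Q|\geq|\bar u|^2.
\]
Choose $\eta$ such that $dC_1\eta(t)\leq\min\{t,\zeta(t/2)/2\}$. By \eqref{eq:spare}, the function $m(t):=\int g_t$ satisfies $m(t)<E$ and $m(t)\leq\|y\|^2+t$. Also $\|\bar u_t\|\leq\|y\|$ and $\|\bar u_t-u_t\|_{H^{-1}}\leq\eta(t)$. Hence $\bar u_t\to y$ strongly as $t\to0$. It follows that $\int(g_t-|\bar u_t|^2)\to0$, and so $g_t\to|y|^2$ in $L^1$.

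\textit{Step 4: After $T_*$.} For $a\in[0,\frac12]$ and $b\in\{\frac12,1\}$, set
\[
g^{a,b}:=g+b\,(E-m(t))\,(1+a\cos2\pi x_1).
\]
By Step 3, Proposition~\ref{prop:ci} applies to $(\bar u,U,g^{a,b})$. It gives weak solutions starting from $y$, which we attach to the solution of Step 1. For $b=1$ their squared norm is $E$ at every later time. Different values of $a$ give different energy densities at each such time. For $b=\frac12$ the squared norm is smaller than $E$. This proves a) and c); note that $y=u_0$ when $T_*=0$.

\textit{Step 5: The set $\cG_*$.} We have $\cG_*=\bigcap_{n,j\geq1}\{u_0:D_0(n)<1/j\}$, and these sets are open by Lemma~\ref{lem:deficit} iii). If $d=2$, then $\cG_*$ contains all smooth data by \eqref{eq:ws}. \qed

\subsection{Proof of Theorem~\ref{thm:liouville}}

Proposition~\ref{prop:strain} will provide fields $v_t$ of controlled strain which are close to the solution. They satisfy no evolution equation. The next lemma shows that they can nevertheless be used to propagate a vorticity bound backward in time.

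\begin{lemma}\label{lem:backward}
Let $L\geq2$ and $0<t_1<t_2\leq\theta\leq1$, with $\log(1/\theta)\leq C_0L$. Let $u$ be a weak solution with constant norm on $[t_1,t_2]$. Let $t\mapsto v_t\in L^2_\sigma$ and $k\geq0$ be measurable. Suppose that, for a.e.\ $t\in(t_1,t_2)$ and for $t=t_2$,
\[
\|u_t-v_t\|\leq e^{-L/2},\qquad-k(t)\Id\leq S(v_t)\leq(d-1)k(t)\Id.
\]
Suppose also that $k(t_2)\leq L/\theta$ and $\int_{t_1}^{t_2}k\leq I\leq L$. Then, with $C\geq1$ depending only on $d$ and $C_0$,
\begin{equation}\label{eq:backward}
\dist_K(u_{t_1})\leq CL^4e^{(2d-3)I}e^{-L/2}\qquad\text{for}\quad K:=\frac{CL^2e^{(d-2)I}}\theta.
\end{equation}
\end{lemma}

\begin{proof}
Set $\delta=e^{-L/2}$, $\ell=\theta e^{-L}$ and $V_t=J_\ell v_t$. Then $\log(e/\ell)\lesssim L$. The field $V$ is smooth in space, with bounds uniform in time, and $S(V_t)\geq-k(t)\Id$. By \eqref{eq:korn} and \eqref{eq:log},
\begin{equation}\label{eq:V}
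\|v_t-V_t\|\lesssim\ell k(t),\qquad\|\nabla V_t\|_\infty\lesssim Lk(t),\qquad\|\nabla^2V_t\|_\infty\lesssim k(t)/\ell.
\end{equation}

\textit{Step 1: A linear problem.} Solve by characteristics, backward from $t_2$,
\[
\partial_t\psi+(V\cdot\nabla)\psi+(\nabla V)^T\psi=0,\qquad\psi_{t_2}=V_{t_2},
\]
and put $w=\mathbb P\psi$ and $\Omega=\Omega(w)=\Omega(\psi)$. Since $(V\cdot\nabla)\psi+(\nabla V)^T\psi=\Omega V+\nabla(V\cdot\psi)$, we have
\begin{equation}\label{eq:w}
\partial_tw=-\mathbb P(\Omega V),\qquad(\partial_t+V\cdot\nabla)\Omega=-\Omega\nabla V-(\nabla V)^T\Omega.
\end{equation}
At a given point, choose an orthonormal basis in which $S(V)$ is diagonal, with eigenvalues $\lambda_i\geq-k$. They sum to zero, so $\lambda_i+\lambda_j\leq(d-2)k$ for $i\neq j$. Hence
\[
\tfrac12(\partial_t+V\cdot\nabla)|\Omega|^2=-\sum_{i\neq j}(\lambda_i+\lambda_j)\Omega_{ij}^2\geq-(d-2)k|\Omega|^2.
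\]
By \eqref{eq:V}, $\|\Omega_{t_2}\|_\infty\lesssim L^2/\theta$. Thus $w_t\in Y_K$ for all $t\in[t_1,t_2]$, with $K$ as in \eqref{eq:backward}.

Differentiating the equation for $\Omega$, and using \eqref{eq:V} and Gr\"onwall's lemma, gives
\[
\|\nabla\Omega_t\|_\infty\lesssim\Big(\frac L{\theta\ell}+\frac{KI}\ell\Big)e^{C'LI}\leq Ke^{C''L^2}.
\]
Therefore, by \eqref{eq:log},
\begin{equation}\label{eq:G}
G:=\sup_{t\in[t_1,t_2]}\|\nabla w_t\|_\infty\lesssim KL^2.
\end{equation}

\textit{Step 2: An energy identity.} Let $z=u-w$. The field $w$ is smooth in space and Lipschitz in time, so it may be used as a test function for $u$. Since $\|u_t\|$ is constant, \eqref{eq:w} gives
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|z\|^2=-\langle u,(u\cdot\nabla)w\rangle+\langle z,\Omega V\rangle.
\]
We have $\langle w,(u\cdot\nabla)w\rangle=0$ and $(w\cdot\nabla)w=\Omega w+\frac12\nabla|w|^2$. Hence
\[
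\langle u,(u\cdot\nabla)w\rangle=\langle z,S(w)z\rangle+\langle z,\Omega w\rangle.
\]
Since $z\cdot\Omega z=0$, we arrive at
\begin{equation}\label{eq:identity}
-\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|z\|^2=\langle z,S(w)z\rangle+\langle z,\Omega(u-V)\rangle.
\end{equation}

\textit{Step 3: Replacing the strain of $w$ by that of $v$.} The bound \eqref{eq:G} is too large to be used as a Gr\"onwall coefficient in \eqref{eq:identity}. Write instead $z=r+y$, with $r=u-v$ and $y=v-w$. By \eqref{eq:korn}, $y\in W^{1,p}$ for all $p<\infty$. It is divergence free, so $\langle y,S(y)y\rangle=0$. Consequently
\begin{align*}
\langle z,S(w)z\rangle&=\langle z,S(v)z\rangle-\big(\langle z,S(y)z\rangle-\langle y,S(y)y\rangle\big)\\
&=\langle z,S(v)z\rangle-\langle r,S(y)(2z-r)\rangle\\
&\leq(d-1)k\|z\|^2+C'(k+G)\,\delta\,(\|z\|+\delta).
\end{align*}
The last term in \eqref{eq:identity} is at most $C'(G\delta+K\ell k)\|z\|$. So $Z:=(\|z\|^2+\delta^2)^{1/2}$ satisfies
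\[
-Z'\leq(d-1)kZ+C'\big((k+G)\delta+K\ell k\big).
\]
Moreover $Z(t_2)\lesssim\delta+\ell k(t_2)\lesssim\delta$. By Gr\"onwall's lemma and \eqref{eq:G},
\[
Z(t_1)\lesssim e^{(d-1)I}\big((1+I+G\theta)\delta+K\ell I\big)\lesssim L^4e^{(2d-3)I}\delta.
\]
Since $w_{t_1}\in Y_K$, this proves \eqref{eq:backward}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
We prove i) and ii) together. Assume $T_*>0$, and let $u$ be the solution on $[0,T_*)$. For i), we may assume $\gamma>0$. Fix $\beta>2\gamma$ with $(d-2)\beta<2$, and set
\[
\Lambda(t)=\beta\log(1/t),\qquad A=\frac4{1-(d-2)\beta/2}.
\]
For ii), set
\[
\Lambda(t)=\exp\big(\tfrac13\sqrt{\log(1/t)}\big),\qquad A=4.
\]

\textit{Step 1: Choice of the time scale.} Let $\tau\in(0,\min\{T_*,1\})$ be small. Since $D_0(\tau)=0$, Lemma~\ref{lem:deficit} iii) gives $\eps>0$ with $D_\eps(\tau)\leq e^{-\Lambda(\tau)}$. Define
\[
\theta:=\inf\{t\in(0,\tau]:D_\eps(t)\leq e^{-\Lambda(t)}\},\qquad L:=\Lambda(\theta),\qquad t_1:=\theta L^{-A}.
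\]
Since $D_\eps\geq\eps$, we have $\theta>0$. As $\tau\to0$, we have $\theta\to0$, $L\to\infty$ and $\log(1/\theta)\lesssim L$. By the monotonicity of $D_\eps$,
\[
e^{-\Lambda(t)}<D_\eps(t)\leq e^{-L}\qquad\text{for }0<t<\theta.
\]
Let $v_t=v^\eps_t$, and let $k$ be as in Proposition~\ref{prop:strain}. Since $u_t\in\cA^0_t\subset\cA^\eps_t$, Lemma~\ref{lem:deficit} i) gives $\|u_t-v_t\|\leq e^{-L/2}$ for $t<\theta$. By \eqref{eq:intk},
\[
I:=\int_{t_1}^\theta k(t)\dd t\leq\tfrac12\big(\Lambda(t_1)-L\big).
\]
In case i), this reads $e^I\leq L^{\beta A/2}$. In case ii), put $\lambda=\log(1/\theta)$. Then
\[
\log(1/t_1)=\lambda+\tfrac43\sqrt\lambda\leq(\sqrt\lambda+\tfrac23)^2,
\]
so $\Lambda(t_1)\leq e^{2/9}L\leq\frac54L$. In both cases, for small $\tau$,
\begin{equation}\label{eq:I}
I\leq L/8,\qquad t_1\leq\theta/2,\qquad L^{-A}e^{(d-2)I}\leq L^{-4}.
\end{equation}
In particular there is $t_2\in(\theta/2,\theta)$ at which \eqref{eq:strain} holds and $k(t_2)\leq2I/\theta\leq L/\theta$. Lemma~\ref{lem:backward} now gives $w\in Y_K$, with $K$ as in \eqref{eq:backward}, such that
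\[
\|u_{t_1}-w\|\lesssim L^4e^{(2d-3)I}e^{-L/2}=:\mathcal E.
\]

\textit{Step 2: From $t_1$ to $0$.} Let $\ell=\theta e^{-L}$. By \eqref{eq:korn}, $\|w-J_\ell w\|\lesssim\ell K\lesssim\mathcal E$. By \eqref{eq:I},
\[
t_1K\log(e/\ell)\lesssim L^{3-A}e^{(d-2)I}\leq L^{-1}.
\]
For small $\tau$, Lemma~\ref{lem:short} i) therefore applies. The smooth solution $W$ with $W_{t_1}=J_\ell w$ exists on $[0,t_1]$, and it satisfies $\int_0^{t_1}\|\nabla W\|_\infty\leq1$ and $W_0\in Y_{e^2K}$.

Since $u$ has constant norm, $t\mapsto-u_{t_1-t}$ is an admissible weak solution. Applying \eqref{eq:ws} to it and to $-W_{t_1-t}$ gives
\begin{equation}\label{eq:final}
\dist_{K'}(u_0)\leq\|u_0-W_0\|\lesssim\mathcal E,\qquad K':=e^2K\geq1/\theta.
\end{equation}

\textit{Step 3: The rates.} In case i), $L=\beta\log(1/\theta)$. For some fixed $C$ we have $K'\lesssim L^C/\theta$ and $\mathcal E\leq L^C\theta^{\beta/2}$. Since $\gamma<\beta/2$, \eqref{eq:final} shows that $(K')^\gamma\dist_{K'}(u_0)\to0$ as $\tau\to0$.

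In case ii), $\mathcal E\leq L^4e^{-3L/8}$, so $\dist_{K'}(u_0)\leq e^{-L/3}$ for small $\tau$. Also $K'\lesssim L^2/\theta$, so $K'\leq\theta^{-2}$ and $L\geq\exp\big(\sqrt{\log K'}/(3\sqrt2)\big)$. Since $3\sqrt2<5$, we get $L/3\geq\exp(\frac15\sqrt{\log K'})$ for small $\tau$. This proves ii).

\textit{Step 4: Proof of iii).} Let $d=2$, and let $(u,M)$ be any subsolution with bound $E=\|u_0\|^2$ starting from $u_0$. Suppose that $\rho_t(w)\leq\delta<1$ for some $w\in Y_K$, $K\geq1$. With $\ell=\delta/K$, \eqref{eq:korn} gives $\rho_t(J_\ell w)\lesssim\delta$. By Lemma~\ref{lem:short} ii) and \eqref{eq:ws}, for each $h\leq c_0/K$ there is $w'\in Y_K$ with
\[
\rho_{t+h}(w')\leq C\delta^{3/4}K^{1/4}\leq\delta^{1/2},
\]
provided $\delta\leq c_1/K$, where $c_1\in(0,1)$ is an absolute constant.

Fix $T>0$ and $A>T/c_0$. Take a large $K$ such that $\dist_K(u_0)\leq\delta:=\exp(-e^{AK})$, and let $n=\lceil TK/c_0\rceil$. Then $\delta^{2^{-n}}\leq c_1/K$. So the previous step can be repeated $n$ times with $h=T/n$, starting from $t=0$. We obtain $E-\|u_T\|^2\leq(c_1/K)^2$. Letting $K\to\infty$ gives $D_0(T)=0$.
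\end{proof}

\subsection{Proof of Corollary~\ref{cor:examples}}

Call $f\in L^2_\sigma$ \emph{rough} if, for some $\gamma\in(0,\frac1{d-2})$, one has $\dist_K(f)\geq K^{-\gamma}$ for all large $K$. Rough data have $T_*=0$ by Theorem~\ref{thm:liouville} i). We check that $u_0$ is rough in each case.

i) For $w\in Y_K$ we have $\|\nabla w\|\leq K$, so $\|\Pi_{>N}w\|\leq K/N$. Hence $\dist_K(u_0)\geq cN^{-h}-K/N$. Taking $N=(2K/c)^{1/(1-h)}$ gives $\dist_K(u_0)\gtrsim K^{-h/(1-h)}$. The inequality $h/(1-h)<1/(d-2)$ is equivalent to $h<1/(d-1)$.

ii) Let $n$ be the unit normal at a point where the jump is non-zero. For small $r$ there is a set $B_r$, of measure comparable to $r$, on which $|u_0(x+rn)-u_0(x)|\geq c>0$. For $w\in Y_K$, H\"older's inequality and \eqref{eq:korn} give
\[
\|w(\cdot+rn)-w\|_{L^2(B_r)}\leq|B_r|^{1/4}\,r\,\|\nabla w\|_{L^4}\lesssim r^{5/4}K.
\]
Thus $2\dist_K(u_0)\geq c'r^{1/2}-Cr^{5/4}K$. Taking for $r$ a small multiple of $K^{-4/3}$ gives $\dist_K(u_0)\gtrsim K^{-2/3}$. This suffices for $d\leq3$.

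iii) In two dimensions, $\|\nabla J_\ell f\|_\infty\lesssim\ell^{-2}\|f\|$. Therefore
\begin{equation}\label{eq:test}
\|J_\ell\,\Omega(u_0)\|_\infty\leq K+C\ell^{-2}\dist_K(u_0).
\end{equation}
Choosing $\ell^{-a}=2K$ gives $\dist_K(u_0)\gtrsim K^{1-2/a}$. \qed

\subsection{Proof of Theorem~\ref{thm:prevalence}}

\textit{Step 1: Every rough direction works.} Let $f$ be rough with exponent $\gamma$. Fix $\gamma'\in(\gamma,\frac1{d-2})$, $g\in L^2_\sigma$ and $R>0$, and set
\[
B_j:=\{a\in[-R,R]:\dist_{2^j}(g+af)\leq2^{-\gamma'j}\}.
\]
The function $K\mapsto\dist_K$ is non-increasing. So by Theorem~\ref{thm:liouville} i), every $a\in[-R,R]$ with $T_*(g+af)>0$ belongs to infinitely many $B_j$.

Let $a,a'\in B_j$ with $r=|a-a'|>0$. Since $Y_K-Y_K\subset Y_{2K}$,
\[
r\dist_{2^{j+1}/r}(f)=\dist_{2^{j+1}}\big((a-a')f\big)\leq2^{1-\gamma'j}.
\]
As $r\leq2R$, for large $j$ the left-hand side is at least $r^{1+\gamma}2^{-\gamma(j+1)}$. Hence
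\[
\operatorname{diam}B_j\lesssim2^{-j(\gamma'-\gamma)/(1+\gamma)}.
\]
It follows that $\sum_j(\operatorname{diam}B_j)^s<\infty$ for every $s>0$. Thus $\limsup_jB_j$ has Hausdorff dimension zero, and $R$ is arbitrary.

The set $\{T_*=0\}=\bigcap_{n\geq1}\{D_0(1/n)>0\}$ is Borel by Lemma~\ref{lem:deficit} iii). Let $\mu$ be the law of $af$, with $a$ uniform in $[0,1]$. This measure shows that $\{T_*=0\}$ is prevalent in every Banach space which embeds continuously in $L^2_\sigma$ and contains $f$.

\textit{Step 2: Choice of $f$.} We use the proof of Corollary~\ref{cor:examples}. In any dimension, the field
\[
f=\sum_{j\geq1}2^{-hj}\cos(2\pi2^jx_1)\,e_2,\qquad0<h<\frac1{d-1},
\]
is rough by case i). For $d=2$, take $f=\nabla^\perp(\chi|x|^{2-a})$, where $\chi$ is a smooth cutoff equal to $1$ near the origin and $0<a<1$. Its scalar vorticity is $(2-a)^2|x|^{-a}$ near the origin, so $f$ is rough by case iii). It belongs to $W^{1,p}$ if $ap<2$, to $C^\alpha$ if $\alpha\leq1-a$, and to $H^s$ if $s<2-a$. Taking $a$ small covers all the stated spaces. \qed

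\section{Further consequences}\label{sec:further}

\begin{corollary}\label{cor:strong}
For every $d\geq2$ and $u_0\in L^2_\sigma$, there is a global weak solution with $\|u_t\|\leq\|u_s\|$ for all $0\leq s\leq t$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:dichotomy} a), every datum has a weak solution of constant norm on some interval $[0,\tau)$ with $\tau>0$. Indeed, take $\tau=T_*$ if $T_*>0$, and $\tau=+\infty$ otherwise.

Order by extension the weak solutions starting from $u_0$ which have non-increasing norm and are defined on intervals $[0,\tau)$. By Zorn's lemma there is a maximal one. Suppose that its $\tau$ is finite. By \eqref{eq:sub1} it has a weak limit $y$ at $\tau$, and $\|y\|\leq\inf_{t<\tau}\|u_t\|$. Restarting from $y$ contradicts maximality.
\end{proof}

\begin{corollary}\label{cor:gaussian}
Let $(e_n)$ be a real orthonormal basis of $L^2_\sigma$ made of Fourier modes, with frequencies $\xi_n$. Let $(X_n)$ be independent standard Gaussian variables, let $h>0$, and set $u_0=\sum_n|\xi_n|^{-h-d/2}X_ne_n$. If $h<1/(d-1)$, then $T_*(u_0)=0$ almost surely. If $d=2$ and $h>1$, then $T_*(u_0)=+\infty$ almost surely.
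\end{corollary}

\begin{proof}
By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely the energy of $u_0$ in the shell $2^j<|\xi|\leq2^{j+1}$ is comparable to $2^{-2hj}$ for all large $j$. So Corollary~\ref{cor:examples} i) applies when $h<1/(d-1)$. If $h>1$, then $u_0$ is almost surely $C^1$, and Theorem~\ref{thm:liouville} iii) applies.
\end{proof}

In two dimensions the threshold $h=1$ is therefore sharp. In three dimensions, Gaussian data with energy spectrum $|\xi|^{-5/3}$ almost surely have a continuum of energy-conserving solutions.

\begin{remark}\label{rem:shear}
The rate in Theorem~\ref{thm:liouville} ii) cannot be improved beyond an exponential one. Let $u_0=(\phi(x_2),0)$, where $\phi$ has zero mean and $\phi'(x_2)=\log|2\sin\pi x_2|$. The fields $J_\ell u_0$ are steady solutions, $\|u_0-J_\ell u_0\|\lesssim\ell$, and $\|\nabla J_\ell u_0\|_\infty$ is comparable to $\log(1/\ell)$ for small $\ell$. By \eqref{eq:test}, $\dist_K(u_0)\geq e^{-CK}$ for large $K$.

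On the other hand, if a subsolution has $\rho_t(u_0)=0$, then \eqref{eq:ws} gives $\rho_{t+h}(u_0)\lesssim\ell^{1-Ch}$. Letting $\ell\to0$ for $h<1/C$ and iterating, we find $T_*(u_0)=+\infty$.
\end{remark}

\appendix
\section{Some useful results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
On bounded time intervals, $\|u^n_t\|$ is bounded. The continuous functions $t\mapsto\langle u^n_t,\varphi\rangle$ are uniformly Lipschitz, up to an error tending to zero. The Arzel\`a--Ascoli theorem and a diagonal argument give the convergence of $u^n$. The total variation of $M^n_t\geq0$ is at most $[M^n_t]$, so a subsequence of $M^n$ converges weakly-$*$ in the dual of $L^1((0,\tau);C(\T^d))$, for every $\tau$.

The linear identity \eqref{eq:sub1} passes to the limit, and extends to smooth $\varphi$ by density. Finally, for $\xi\in\R^d$ and $\phi\geq0$ continuous and compactly supported,
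\[
\iint\phi\,\xi\cdot\mathrm dM_t\,\xi\dd t\geq\liminf_n\iint\phi\,(u^n\cdot\xi)^2\dd x\dd t\geq\iint\phi\,(u\cdot\xi)^2\dd x\dd t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
By time reversal, we may take $t\geq0$. Fix an integer $m>d/2+2$. We have $J_\ell w\in Y_K$ and $\|J_\ell w\|_{H^m}\lesssim K\ell^{-m}$. By \eqref{eq:classical}, $\|\nabla\Omega(W_t)\|_\infty\lesssim K\ell^{-m}e^{C_m\Gamma(t)}$.

As long as $\Gamma\leq1$, we have $W_t\in Y_{e^2K}$, and \eqref{eq:log} gives $\Gamma'\leq CK\log(e/\ell)$. Point i) follows by a continuity argument if $c_0\leq1/(2C)$.

If $d=2$, then $W_t\in Y_K$ for all $t$, and \eqref{eq:log} gives $\Gamma'\leq CK(\log(e/\ell)+\Gamma)$. Hence $\Gamma(t)\leq(e^{CKt}-1)\log(e/\ell)$, which gives ii) for small $c_0$.
\end{proof}

\begin{thebibliography}{BDLS11}

\bibitem[BDLS11]{BDLS11} Y.~Brenier, C.~De Lellis and L.~Sz\'ekelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.}, 305:351--361, 2011.

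\bibitem[Cha10]{Cha10} D.~Chae. On the generalized self-similar singularities for the Euler and the Navier--Stokes equations. \emph{J. Funct. Anal.}, 258:2865--2883, 2010.

\bibitem[CZZ26]{CZZ26} A.~Cheskidov, Z.~Zeng and D.~Zhang. Admissible solutions of the Euler equations. arXiv:2610.22491, 2026.

\bibitem[DLS10]{DLS10} C.~De Lellis and L.~Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

\bibitem[DRIS23]{DRIS23} L.~De Rosa, M.~Inversi and G.~Stefani. Weak-strong uniqueness and vanishing viscosity for incompressible Euler equations in exponential spaces. \emph{J. Differential Equations}, 366:833--861, 2023.

\bibitem[DW26]{DW26} J.~Demmel and E.~Wiedemann. Global existence of admissible weak solutions for the incompressible Euler equations. arXiv:2612.15427, 2026.

\bibitem[Gal26]{Gal26} L.~Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100, 2026.

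\bibitem[HSY92]{HSY92} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.}, 27:217--238, 1992.

\bibitem[Las20]{Las20} R.~Lasarzik. Maximal dissipative solutions for incompressible fluid dynamics. arXiv:2001.01512, 2020.

\bibitem[MB02]{MB02} A.~J.~Majda and A.~L.~Bertozzi. \emph{Vorticity and incompressible flow}. Cambridge University Press, 2002.

\bibitem[Men23]{Men24} F.~Mengual. Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data. arXiv:2304.09578, 2023.

\bibitem[MS23]{MS23} F.~Mengual and L.~Sz\'ekelyhidi Jr. Dissipative Euler flows for vortex sheet initial data without distinguished sign. \emph{Comm. Pure Appl. Math.}, 76:163--221, 2023.

\bibitem[SW12]{SW12} L.~Sz\'ekelyhidi Jr. and E.~Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.}, 206:333--366, 2012.

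\bibitem[Sze11]{Sze11} L.~Sz\'ekelyhidi Jr. Weak solutions to the incompressible Euler equations with vortex sheet initial data. \emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

\bibitem[Wie11]{Wie11} E.~Wiedemann. Existence of weak solutions for the incompressible Euler equations. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 28:727--730, 2011.

\bibitem[Yud63]{Yud63} V.~I.~Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}
\end{document}
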